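# Dehn functions of subgroups of a single right-angled Artin group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct one right-angled Artin group whose subgroups of type F have Dehn functions $n^\alpha$ for all algebraic and many transcendental $\alpha\ge2$, Dehn functions of intermediate growth, and Dehn functions exceeding any given recursive function. For every $m\ge2$, the same functions are realized by subgroups of right-angled Artin groups that are of type $F_m$ but not $F_{m+1}$. In particular, there is no recursive bound on the Dehn functions of finitely presented subgroups of CAT(0) groups, or of finitely presented linear groups.

## 1. Introduction

Write $f\preceq g$ if $f(n)\le Cg(Cn)+Cn$ for some $C$ and all $n\ge1$. Write $f\simeq g$ if $f\preceq g\preceq f$. The Dehn function of $G$ is $\delta_G$. A group is of *type F* if it has a finite classifying space. We abbreviate "right-angled Artin group" to RAAG, and $\mathbb F$ is the free group of rank two.

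### Previous results

Brady, Guralnik and Lee [BGL] constructed CAT(0) cubical groups with subgroups of type $F_2$ but not $F_3$ whose Dehn functions are $n^{d+3}$ ($d$ an integer) or $e^n$. The best results I know of on the range of such Dehn functions are these.

- **Subgroups of CAT(0) groups.** Brady and Forester [BF] obtained $n^\alpha$ for a dense set of $\alpha\ge2$. Brady and Tran [BT] obtained the iterated exponentials $\exp^{(j)}(n^\alpha)$ for a dense set of $\alpha\ge1$. Bridson asked whether there is a universal upper bound; see [BT, §1].
- **Subgroups of RAAGs.** Bridson [B] obtained $e^n$. Brady and Soroko [BS] obtained $n^k$ for every positive integer $k$, and asked for examples of other types.
- **Residually finite groups.** Kharlampovich, Myasnikov and Sapir [KMS] obtained arbitrarily large recursive Dehn functions, but their groups are not linear. Gersten asked whether the Dehn functions of linear groups have a uniform upper bound; see [KMS, §1.1].

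### New results

Call $f:\{1,2,\dots\}\to[1,\infty)$ **admissible** if:

1. $f(n)/n^2$ is nondecreasing, and $f(n)\ge cn^{2+\epsilon}$ for some $c,\epsilon>0$;
2. some positive integer-valued function $\varphi(k)=\frac12\log_2f(2^k)+O(1)$ is computed by a deterministic Turing machine, with binary input and output, in space $o(\varphi(k))$.

**Theorem 1.** *There is a finitely generated RAAG $\mathbf A$ with the following property. Let $f$ be admissible, or let $f(n)=n^2(\log n)^\beta$ with $\beta\ge0$ rational. Then:*

*(a) $\mathbf A$ has a subgroup of type F with Dehn function $\simeq f$.*

*(b) For every $m\ge2$, the RAAG $\mathbf A\times\mathbb F^{m+1}$ has a subgroup of type $F_m$ but not $F_{m+1}$ with Dehn function $\simeq f$.*

The following functions are admissible, up to $\simeq$.

- **Powers.** Take $n^\alpha$, where $\alpha>2$ can be approximated within $2^{-j}$ in space $o(2^j)$. To compute $\varphi(k)$, use $j=\lceil\log_2k\rceil$. This includes every algebraic $\alpha>2$, as well as $e$, $\pi$ and $\log_25$.
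- **Intermediate and exponential growth.** Take $n^{\log_2n}$, or $\exp^{(j)}(n^\beta)$ with $j\ge1$ and $\beta>0$ computable in polynomial time. Multiplying by $n^2$ does not change the equivalence class and ensures condition 1. The function $\varphi(k)$ can be computed in space polynomial in $\log\varphi(k)$.
- **A function exceeding any given recursive function $F$.** Fix a Turing machine that, on input $k$, writes $F(1),\dots,F(2^{k+1})$ in unary. Let $R(k)$ be the sum of its running times on inputs $0,\dots,k$. Take $f(n)=n^2\,4^{2^{R(\lfloor\log_2n\rfloor)}}$. Then $\varphi(k)=k+2^{R(k)}$ is computable in space $O(R(k))$.

RAAGs are CAT(0) cubical groups. They are linear over $\mathbb Z$ [DJ] and embed in mapping class groups [Ko]. Hence:

**Corollary.** *There are a CAT(0) cubical group, a group $\mathrm{SL}(N,\mathbb Z)$, and a mapping class group, in each of which the Dehn functions of the subgroups of type F have no common recursive upper bound.*

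This answers the questions of Bridson and Gersten negatively for recursive bounds. That is the most one can ask, since any countable family of functions has some common bound up to $\preceq$. Theorem 1 also supplies the examples requested by Brady and Soroko.

The case $m=2$ contains all the Dehn functions in the main theorem of [BGL]. Unlike the groups there, ours are not constructed as kernels of maps to $\mathbb Z$. This is unavoidable above exponential growth, by the Gersten–Short bound recalled in [BGL, §4]. We do not claim to classify all Dehn functions of subgroups of RAAGs.

### Method and sources

We attach a group to a counter machine. If the configuration graph of the machine is a tree, the group embeds in a RAAG, however large the running time is. A potential argument then gives a sharp isoperimetric inequality.

Sectors, bands and a hub come from the Novikov–Boone construction and from S-machines [SBR, O]. Those two papers realize very general Dehn functions among all finitely presented groups, under a weaker computability condition on $\alpha$ than ours. Machines with tree-like configuration graphs are used in [KMS] to obtain residual finiteness. Our embedding uses differences of commuting generators, as in Bestvina–Brady groups [BB]. Counter machines also appear in Kazachkov's work [Ka] on the membership problem in RAAGs.

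We use Britton's lemma, van Kampen's lemma, the link condition and basic facts about polygons of groups as in [BH].

## 2. Machines and their complexes

A *machine with $d$ counters* has a finite set $S$ of states, a distinguished state $s_0$, and finitely many *rules*
$$\theta=(s,s',J,\xi,\eta),\qquad s,s'\in S,\quad J\subseteq\{1,\dots,d\},\quad \xi,\eta\in\mathbb Z^d.$$
Put $L_\theta=\{z\in\mathbb Z^d:z_j=0\text{ for }j\in J\}$.

The *configuration graph* has vertex set $S\times\mathbb Z^d$. For each rule $\theta$ and each $z\in L_\theta$, it has an edge labelled $\theta$ from $(s,\xi+z)$ to $(s',\eta+z)$. Read backwards, this edge has the formal label $\theta^{-1}=(s',s,J,\eta,\xi)$. The *size* of $(s,v)$ is the $\ell^1$-norm $\|v\|$.

A **tree machine** is a machine whose entire configuration graph is a tree. Its *root* is $(s_0,0)$. Consider the geodesics to the root from configurations of size at most $n$. Let $\tau(n)$ be their maximal length, and let $P(n)$ be the maximal size of a configuration on them. Put
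$$\kappa(n)=\max\bigl(1,\ \max_{1\le r\le n}\tau(r)/r\bigr).$$

**Theorem 2.** *For every $d$ there is a finitely generated RAAG $\mathbf A_d$ such that each tree machine with $d$ counters gives a subgroup $G\le\mathbf A_d$ of type F with*
$$P(n)^2\ \preceq\ \delta_G(n)\ \preceq\ n^2\kappa(n)^2.$$

Fix a tree machine through Section 5. Constants $C$ and implied constants depend only on it.

### The complex $Y$

For each state take a cubical torus $T^d$ with one vertex and with edges $c_1,\dots,c_d$. For each rule $\theta$, join the tori of $s$ and $s'$ by a cylinder $T_\theta\times[0,1]$, where $T_\theta$ is the subtorus spanned by the $c_j$ with $j\notin J$. Call the new edge $\theta$.

The result $Y$ is a graph of tori with $\pi_1$-injective attaching maps, so it is aspherical. The rule edges form a connected graph $\Gamma$, and $Y$ retracts onto $\Gamma$ by collapsing the tori.

Write $\sim$ for homotopy rel endpoints in $Y$. Put $c(v)=c_1^{v_1}\cdots c_d^{v_d}$, at the state determined by context. Then $c(z)\theta\sim\theta c(z)$ for $z\in L_\theta$. Define
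$$\sigma_0(\theta)=\theta,\qquad \sigma_1(\theta)=c(\xi)^{-1}\theta\,c(\eta),$$
and extend to paths in $\Gamma$ by concatenation. **Subscripts of $\sigma$ are read modulo 2.** Note that $\sigma_i(\theta^{-1})=\sigma_i(\theta)^{-1}$, and that $\sigma_i(w)$ retracts to $w$.

**Lemma 3.** *Let $w,w'$ be reduced paths in $\Gamma$.*

*(a) A null-homotopic loop in $Y$ of length $\ell$ containing $r$ torus edges has area at most $r\ell$.*

*(b) If $w$ runs from $s$ to $s'$, then $c(v)\sigma_1(w)\sim\sigma_0(w)c(v')$ if and only if $w$ labels a path from $(s,v)$ to $(s',v')$ in the configuration graph.*

*(c) Suppose $p\,\sigma_i(w)\,p'\sim\sigma_j(w')$, where $|p|+|p'|\le r$ and $r\ge1$. If $i\equiv j\pmod2$, there is a homotopy of area $O(r(|w|+r))$. Otherwise $|w|+|w'|=O(r+\tau(Cr))$.*

*Proof.* (a) The label of the loop is trivial in the RAAG on the $c_j$ and the rules, in which the $c_j$ commute and $\theta$ commutes with $c_j$ for $j\notin J$. A nonempty trivial word in a RAAG has a subword $xux^{-1}$ in which every letter of $u$ commutes with the letter $x$. Each of these commutations can be performed across a square of $Y$. Cancelling the pair costs at most $\ell$ if $x$ is a torus edge, and at most $r$ if it is a rule edge. Induct.

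(b) For $z\in L_\theta$ we have $c(\xi+z)\sigma_1(\theta)\sim\theta c(\eta+z)$. This proves one direction.

Conversely, suppose $\sigma_0(w)^{-1}c(v)\sigma_1(w)c(v')^{-1}$ is null-homotopic, and let $\theta$ be the first letter of $w$. As $w$ is reduced, the only possible Britton pinch is $\theta^{-1}c(v)c(\xi)^{-1}\theta$. Thus $v-\xi\in L_\theta$, so $\theta$ applies to $(s,v)$. Induct on $|w|$.

(c) Retracting to $\Gamma$ gives $|w'|\le|w|+r$. So the case $i\equiv j\equiv0$ follows from (a).

The substitution $\theta\mapsto\sigma_1(\theta)$, $c_j\mapsto c_j$ is an automorphism of the free groupoid of edge paths. It and its inverse take boundaries of squares to null-homotopic loops. Hence they change lengths and areas by bounded factors. This reduces the case $i\equiv j\equiv1$ to the previous one.

Now let $i\not\equiv j$. We may assume $|w|>2r$. Lift to $\widetilde Y$ and project to the Bass–Serre tree. The paths $\sigma_i(w)$ and $\sigma_j(w')$ project to geodesics. Apart from at most $r$ edges of each, these geodesics coincide, with the same orientation. Let $w''$ label the common part.

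The initial points of the corresponding lifts of $\sigma_0(w'')$ and $\sigma_1(w'')$ lie in one lifted torus. So they differ by some $c(v)$. They are also joined by a path of length $O(r)$. Exponent sums of the $c_j$ are homotopy invariants, so $\|v\|=O(r)$. The same holds at the terminal points.

By (b), $w''$ labels a path without backtracking between two configurations of size at most $Cr$. The configuration graph is a tree, so $|w''|\le2\tau(Cr)$. ∎

We record a consequence:

**(★)** *If $w,w'$ are reduced loops at $s_0$ and $\sigma_0(w)\sim\sigma_1(w')$, then both are empty.*

Indeed, retracting gives $w=w'$. By (b), $w$ then labels a closed path without backtracking in the configuration tree.

### The complex $X$

Take copies $Y_i$ of $Y$, for $i\in\mathbb Z/18$, called *sectors*. For each $i$, attach a *band* $\Gamma\times[0,1]$ with one end in $Y_{i-1}$ and the other in $Y_i$. Use the map $\sigma_i$ at both ends.

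For each state, the band has one edge from $Y_{i-1}$ to $Y_i$. We denote all these edges by $q_i$. Its 2-cells give the relations $\sigma_i(\theta)q_i=q_i\sigma_i(\theta)$. Thus moving $\sigma_i(w)$ across band $i$ costs area $|w|$.

Finally, attach one 2-cell, the *hub*, along the loop $q_1q_2\cdots q_{18}$ at state $s_0$. Call the resulting finite complex $X$, and put $G=\pi_1X$.

## 3. A map to a RAAG

Let $A$ be the RAAG generated by the rules and by letters $a_{i,j}$, for $i\in\mathbb Z/18$ and $1\le j\le d$, with these relations:

- for each $i$, the $2d$ letters $a_{i,j},a_{i+1,j}$ ($1\le j\le d$) commute with one another;
- a rule $\theta=(s,s',J,\xi,\eta)$ commutes with $a_{i,j}$ whenever $j\notin J$.

Put $a_i(v)=\prod_ja_{i,j}^{v_j}$ and $Z_i=a_i(\mathbb Z^d)$. Let $\Theta$ be the subgroup generated by the rules, and set
$$E_i=\langle\Theta,Z_i\rangle,\qquad V_i=\langle\Theta,Z_i,Z_{i+1}\rangle.$$
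These subgroups are generated by subsets of the standard generators, so $E_i\cap E_{i+1}=\Theta$.

We define a multiplicative map $\iota$ from edge paths in $X$ to $A$. Send each $q_i$ to $1$. On $Y_i$, let $e$ and $o$ be the even and odd members of $\{i,i+1\}$, and put
$$\iota(c(v))=a_e(-v)a_o(v),\qquad \iota(\theta)=a_e(-\xi)\,\theta\,a_e(\eta).$$
This respects the squares of $Y_i$. For both $h=i$ and $h=i+1$, direct calculation gives
$$\iota(\sigma_h(\theta))=a_h(-\xi)\,\theta\,a_h(\eta)\in E_h.$$
Hence $\iota$ respects the band relations. It respects the hub as well, so it induces a homomorphism $G\to A$.

**Lemma 4.** *Let $g$ be a path in $Y_i$, and let $\{h,h'\}=\{i,i+1\}$.*

*(a) If $g$ is a loop and $\iota(g)=1$, then $g$ is null-homotopic in $Y_i$.*

*(b) If $\iota(g)\in E_h$, then $g\sim\sigma_h(w)$ for some reduced $w$.*

*(c) If $\iota(g)\in E_hE_{h'}$, then $g\sim\sigma_h(u)^{-1}\sigma_{h'}(u')$ for reduced paths $u,u'$ starting at $s_0$.*

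*Proof.* The group $V_i$ is a multiple HNN extension of $Z_e\times Z_o$. The stable letter $\theta$ centralizes $a_e(L_\theta)a_o(L_\theta)$.

Homotope $g$ to a Britton-reduced path $c(v_0)\theta_1c(v_1)\cdots\theta_kc(v_k)$. In the image of a subpath $\theta c(v)\theta^{-1}$, the coefficient between the two stable letters is $a_e(-v)a_o(v)$. This gives a pinch only if $v\in L_\theta$. So the image of $g$ is also Britton-reduced, and (a) follows.

*Claim.* Suppose $k\ge1$ and some reduced expression for $\iota(g)$ has its first coefficient in $Z_h$. Then $g\sim\sigma_h(\theta_1)g'$, where $g'$ has $k-1$ rule edges.

Let $\xi,\eta$ be the vectors of $\theta_1$. By Britton's lemma, the first coefficient equals $a_e(-v_0-\xi)a_o(v_0)$ modulo $a_e(L_{\theta_1})a_o(L_{\theta_1})$. If $h=e$, then $v_0\in L_{\theta_1}$, and $c(v_0)\theta_1\sim\theta_1c(v_0)$. If $h=o$, then $z=v_0+\xi\in L_{\theta_1}$, and $c(v_0)\theta_1\sim\sigma_1(\theta_1)c(z-\eta)$. This proves the claim.

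Part (b) follows by induction on $k$, because $\iota(c(v))\in E_h$ forces $v=0$.

For (c), write $\iota(g)=xy$, where $x$ and $y$ are words in the generators of $E_h$ and $E_{h'}$. Choose them with the least total number of rule letters. Then $xy$ is reduced. Indeed, a pinch across the junction has the form $\theta a_h(z)a_{h'}(z')\theta^{-1}$ with $z,z'\in L_\theta$, and deleting its two rule letters would contradict minimality.

If $x$ contains a rule letter, apply the claim to $g$. If only $y$ does, apply it to $g^{-1}$ with index $h'$. The remaining path still has image in $E_hE_{h'}$. By induction,
$$g\sim\sigma_h(w)\,c(v)\,\sigma_{h'}(w'),$$
with $c(v)$ at some state $s$.

The configuration graph is connected. Let $u_0$ label the geodesic from the root to $(s,(-1)^hv)$. Lemma 3(b) gives $c(v)\sim\sigma_h(u_0)^{-1}\sigma_{h'}(u_0)$. Take $u$ and $u'$ to be the reductions of $u_0w^{-1}$ and $u_0w'$. ∎

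The *syllables* of a loop in $X$ are the possibly empty sector paths between consecutive $q$-edges.

**Lemma 5.** *Let $\gamma$ be a loop in $X$ that contains a $q$-edge and satisfies $\iota(\gamma)=1$. Up to cyclic permutation and reversal, $\gamma$ contains one of the following.*

*(P) A subpath $q_h^{\pm1}g\,q_h^{\mp1}$, where $g$ is a syllable and $g\sim\sigma_h(w)$ for some $w$.*

*(H) A subpath $q_{b+1}g_1q_{b+2}\cdots g_{15}q_{b+16}$ with syllables*
$$g_i\sim\sigma_{b+i}(u_i)^{-1}\sigma_{b+i+1}(u_{i+1}),$$
*where $u_1,\dots,u_{16}$ are reduced paths starting at $s_0$.*

*Proof.* Let $\mathcal D$ be the complex of 18-gons with vertices $xV_i$, edges $xE_i$ and faces $x\Theta$, for $x\in A$. By its presentation, $A$ is the direct limit of this polygon of subgroups. Hence $\mathcal D$ is simply connected [BH, II.12]. Its vertex links are bipartite. They have no double edges, because $E_i\cap E_{i+1}=\Theta$. So they have girth at least 4.

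The loop $\gamma$ determines a closed edge path in $\mathcal D$: a letter $q_i^{\pm1}$ preceded by a prefix with image $x$ gives the edge $xE_i$. If this path backtracks, the intervening syllable has image in the corresponding $E_h$. Lemma 4(b) then gives (P).

Otherwise, the path has a subpath that is a simple closed loop. Fill that loop by a minimal van Kampen diagram. The diagram is a disc, and its interior vertices have valence at least 4. Its faces are embedded, since the vertices of a face have distinct types $i$.

Call a boundary vertex *free* if it has exactly one corner. Let $\nu(F)$ be the number of free vertices of a face $F$. Give every corner angle $\pi/2$. Then each face has curvature $-14\pi/2$, each free vertex has curvature $\pi/2$, and all other vertices have nonpositive curvature. Gauss–Bonnet gives
$$\sum_F(\nu(F)-14)\ge4.$$

We claim that some face has 15 consecutive free vertices, none of which is the base point of the simple loop. This is clear if there is only one face. Otherwise each face has an interior edge, so $\nu(F)\le16$. At least two faces therefore have $\nu(F)\ge15$. Choose one that does not have the base point as a free vertex. It has at most three non-free vertices, and each is an endpoint of one of its interior edges. They are therefore consecutive, which proves the claim.

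Thus $\gamma$ follows 16 consecutive edges of a face $y\Theta$. Reverse $\gamma$ if necessary, and take $b=0$ to simplify notation. We obtain a subpath $q_1g_1\cdots g_{15}q_{16}$. Let $x_i$ be the image of the prefix before its letter $q_i$. Then $x_i\in yE_i$, so $\iota(g_i)=x_i^{-1}x_{i+1}\in E_iE_{i+1}$.

By Lemma 4(c), $g_i\sim\sigma_i(u_i)^{-1}\sigma_{i+1}(u'_{i+1})$ for reduced paths starting at $s_0$. It remains to show that $u_i=u_i'$ for $2\le i\le15$. We have
$$y_i:=x_i\,\iota(\sigma_i(u_i))^{-1}=x_{i+1}\,\iota(\sigma_{i+1}(u'_{i+1}))^{-1}\in yE_i\cap yE_{i+1}=y\Theta.$$
Hence $\iota(\sigma_i(u_iu_i'^{-1}))=y_i^{-1}y_{i-1}\in\Theta\le E_{i+1}$. Lemma 4(b) and (★) give $u_i=u_i'$. ∎

## 4. Injectivity and the upper bound

**Proposition 6.** *A loop $\gamma$ in $X$ of length $n$ with $\iota(\gamma)=1$ is null-homotopic, with area $O(n^2\kappa(Cn)^2)$.*

*Proof.* Write $\kappa=\kappa(Cn)$ for a sufficiently large constant $C$. We remove $q$-edges using Lemma 5, and pay for each removal with a potential.

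**Blocks.** Throughout the process, each syllable is divided into *blocks* with positive integer weights. A block is one of the following:

- a single edge, of weight 1;
- a *segment* $\sigma_h(w)$, with $w$ reduced and weight at least $\max(1,|w|)$.

The length of a block is at most a constant times its weight. Initially every sector edge is a block. The total weight will never change, so it is at most $n$. The potential
$$\Phi=\sum_{\text{blocks}}(\text{weight})^2$$
is therefore at most $n^2$.

For a list of blocks, let $\ell$ be its total weight. Its *defect* $r$ is $\ell$ minus the largest weight. Both are zero for an empty list.

Suppose a nonempty list, read as a path in $Y$, is homotopic to $\sigma_h(w)$ with $w$ reduced. Retracting to $\Gamma$ gives $|w|\le\ell$. So we may *merge* the list into the segment $\sigma_h(w)$, with weight $\ell$. The sum of the old squared weights is at most $\ell(\ell-r)$. Thus
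$$\text{merging increases }\Phi\text{ by at least }\ell r\ge r^2.\tag{1}$$
Moreover,
$$\text{the list is homotopic in }Y\text{ to }\sigma_h(w)\text{ with area }O(\kappa^2\ell(r+1)).\tag{2}$$

To prove (2), single out a heaviest block. The others have total length $O(r)$. If the heaviest block is a segment of the same parity as $h$, use the first part of Lemma 3(c). If it is a segment of the other parity, the second part shows that both paths have length $O(\kappa(r+1))$. This length bound also holds if it is a single edge. In these two cases, use Lemma 3(a) and $r+1\le\ell$.

We now show that in either case of Lemma 5 the number of $q$-edges can be reduced at cost
$$O(\kappa^2(\Delta\Phi+n)),\tag{3}$$
where $\Delta\Phi\ge0$ is the increase in potential.

**Case (P).** Merge the blocks of $g$, if any, into $\sigma_h(w)$. Move this segment across band $h$ at cost $|w|\le n$, and cancel the two $q$-edges. By (1) and (2), the cost satisfies (3).

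**Case (H).** Take $b=0$; the general case differs only by a shift of indices. Write $[w]$ for the reduction of a path $w$ in $\Gamma$.

Consider the four disjoint triples $(g_a,g_{a+1},g_{a+2})$ with $a\in\{1,5,9,13\}$. Choose one of least total weight $\mu$. The *left list* consists of the blocks of $g_1,\dots,g_{a-1}$. The *right list* consists of those of $g_{a+3},\dots,g_{15}$.

Since $a$ is odd, these lists, read in $Y$, are homotopic to $\sigma_1([u_1^{-1}u_a])$ and $\sigma_0([u_{a+3}^{-1}u_{16}])$. Replace the subpath in (H) by
$$\sigma_1([u_1^{-1}u_a])\;g_a\;q_{18}^{-1}\;g_{a+1}\;q_{17}^{-1}\;g_{a+2}\;\sigma_0([u_{a+3}^{-1}u_{16}]).\tag{4}$$
The three sector paths in (4) lie in $Y_{18}$, $Y_{17}$ and $Y_{16}$. The chosen triple keeps its blocks, and each of the two lists is merged.

Let $r_L,r_R$ be the defects of the lists, and put $r=1+r_L+r_R+\mu\le n+1$. One of the lists contains two of the other three triples. A heaviest block of that list misses one of them, so $\mu\le\max(r_L,r_R)$. By (1),
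$$r^2=O(1+\Delta\Phi).\tag{5}$$

It remains to construct a homotopy to (4) and bound its area. Choose a heaviest block in each nonempty list, and call the syllable containing it *heavy*. Every other syllable has length $O(r)$; call these *light*. There are at most two heavy syllables, and they are not adjacent.

*Step 1: make the end syllables light.* Suppose $g_1$ is heavy. Then $g_2$ is light and belongs to the left list. Apply (2) to $g_1g_2\sim\sigma_1([u_1^{-1}u_3])$, working in $Y_1$, and then cross band 1. This replaces
$$q_1g_1\quad\text{by}\quad\sigma_1([u_1^{-1}u_3])\,q_1\,g_2^{-1}.$$
The weight and defect of $g_1g_2$ are at most those of the left list. So the cost satisfies (3).

Leave the new initial segment in place. The rest is again a path of form (H), with $g_2^{-1}$ in place of $g_1$ and $u_3$ in place of $u_1$. Its first syllable is light. Transforming this new path into its version of (4) suffices, because $\sigma_1([u_1^{-1}u_3])\sigma_1([u_3^{-1}u_a])$ is freely equal to $\sigma_1([u_1^{-1}u_a])$.

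Symmetrically, if $g_{15}$ is heavy, replace $g_{15}q_{16}$ by $g_{14}^{-1}q_{16}\sigma_0([u_{14}^{-1}u_{16}])$, and replace $u_{16}$ by $u_{14}$.

*Step 2: cross the hub.* Now every $u_i$ occurs in the relation $\sigma_j(u_j)g_j\sim\sigma_{j+1}(u_{j+1})$ for some light $g_j$. Lemma 3(c) gives $|u_i|=O(\kappa r)$ for all $i$.

Suppose a remaining heavy syllable $g_j$ has a segment $\sigma_h(w)$ as its chosen block. Retracting to $\Gamma$ gives $|w|\le|u_j|+|u_{j+1}|+O(r)$. Hence all fifteen syllables have length $O(\kappa r)$.

Replace each $g_i$ by $\sigma_i(u_i)^{-1}\sigma_{i+1}(u_{i+1})$, and move the paths $\sigma_i(u_i)$ across their bands. By Lemma 3(a), this costs $O(\kappa^2r^2)$. The result is
$$\sigma_1(u_1)^{-1}\,q_1\cdots q_{16}\,\sigma_0(u_{16}),$$
with all $q$-edges at state $s_0$. In the same way, and with the same bound, (4) is homotopic to
$$\sigma_1(u_1)^{-1}\,q_{18}^{-1}q_{17}^{-1}\,\sigma_0(u_{16}).$$
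These two paths differ by the hub. By (5), the total cost satisfies (3).

**Conclusion.** After at most $n$ moves, the loop lies in one sector and has length $O(n)$. By Lemmas 4(a) and 3(a), it bounds a disc of area $O(n^2)$. The increases $\Delta\Phi$ sum to at most $n^2$. So the costs (3) sum to $O(\kappa^2n^2)$. ∎

Proposition 6 shows that $G\to A$ is injective, and gives the upper bound in Theorem 2.

To remove the dependence of $A$ on the machine, group the rules by their sets $J$. Then $A$ is a graph product of the cyclic groups $\langle a_{i,j}\rangle$ and of one free group, possibly trivial, for each $J\subseteq\{1,\dots,d\}$. The underlying graph depends only on $d$. Embed each of these free groups in $\mathbb F$. By the normal form theorem for graph products [Gr], embeddings of vertex groups induce an embedding of graph products. So $A$ embeds in a RAAG $\mathbf A_d$ that depends only on $d$.

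## 5. Asphericity and the lower bound

**Lemma 7.** *$X$ is aspherical, so $G$ is of type F.*

*Proof.* By Lemma 4(a), each lifted sector in $\widetilde X$ is a copy of the contractible space $\widetilde Y$. The maps $\sigma_i$ are $\pi_1$-injective, as the retraction to $\Gamma$ shows. So each lifted band is a tree times an interval.

Collapse each lifted sector to a point. Each lifted band becomes the suspension of a tree; collapse it to an edge. These operations are homotopy equivalences. They yield a simply connected complex whose faces are the lifted hubs.

Its vertex links are bipartite. A double edge in a link would give two distinct hub vertices in one lifted sector, joined both by a lift of some $\sigma_0(w)$ and by a lift of some $\sigma_1(w')$. Here $w,w'$ are reduced loops at $s_0$, so this contradicts (★). Thus the links have girth at least 4. With regular Euclidean 18-gons as faces, the complex is CAT(0), hence contractible. ∎

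**Lemma 8.** $P(n)^2\preceq\delta_G(n)$.

*Proof.* Choose $(s,v)$ of size at most $n$ whose geodesic to the root attains size $P(n)$. Let $u$ label this geodesic, read from the root. At state $s$, consider the loop
$$\gamma=q_1c(v)^{-1}q_2c(v)\cdots q_{17}c(v)^{-1}q_{18}c(v).$$
Its length is at most $18(n+1)$. By Lemma 3(b), its $i$th syllable is homotopic to $\sigma_i(u)^{-1}\sigma_{i+1}(u)$.

So $\gamma$ has a standard filling, made of the hub, 18 strips in the bands, and one disc in each sector. Lift this filling to $\widetilde X$. Let $\widetilde Y$ be the lift of $Y_0$ containing the corresponding disc. The boundary of that disc is a lift $\omega$ of $\sigma_0(u)c(v)\sigma_1(u)^{-1}$.

Take any other filling of the lifted loop, and consider its cellular 2-chain. By Lemma 7, it differs from the standard chain by the boundary of a 3-chain. Every 3-cell lies in a lifted sector. Therefore the part of this 2-chain lying in $\widetilde Y$ also has boundary $\omega$.

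Suppose the $t$th letter $\theta_t$ of $u$ is applied to the vector $v_t=\xi_t+z_t$. It determines a lifted cylinder $\widetilde T_{\theta_t}\times[0,1]$ in $\widetilde Y$. These cylinders are distinct because $u$ is reduced. The loop $\omega$ crosses the $t$th cylinder exactly twice, in opposite directions, at lattice points differing by $z_t$.

The squares of the chain that cross this cylinder project to a 1-chain in the lattice joining those two points. So there are at least $\|z_t\|$ of them, counted with multiplicity. Hence
$$\operatorname{Area}(\gamma)\ge\sum_t\|z_t\|\ge\sum_t\max(0,\|v_t\|-C).$$
Along the geodesic the size starts at $0$, changes by a bounded amount at each step, and reaches $P(n)$. The sum is therefore at least $P(n)^2/C'-C'$ for a constant $C'$. ∎

This completes the proof of Theorem 2.

## 6. Programming tree machines

**Proposition 9.** *There is an absolute constant $d$ with the following property. Let $t=\sqrt f$ with $f$ admissible, or let $t(n)=n(\log_22n)^{\beta/2}$ with $\beta\ge0$ rational. Then some tree machine with $d$ counters satisfies $\tau(n)\le Ct(Cn)$ and $P(n)\ge t(n)/C$ for a constant $C$.*

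Two points need care. Rules can test equalities but not inequalities. Also, the bound on $\tau$ must hold for all configurations, including those that no intended computation reaches.

### Modules

A *module* is a finite set of states, one of which is its entry state. It has internal rules, and *exit rules* that will lead to entry states of modules. Each of its configurations chooses one incident edge as its *next step*. Every internal edge must be chosen by exactly one endpoint, and every exit edge by its source. The root is the only configuration that chooses no edge.

Suppose we connect finitely many modules, and following next steps always leads to the root. Then the configuration graph is a tree, and these forward paths are its geodesics to the root.

Write $\mathbf e_x$ for the basis vector of a counter $x$. We use four basic modules.

**Stop.** This has the single state $s_0$. For each $j$ it has a loop rule with $J=\{1,\dots,j-1\}$, $\xi=0$ and $\eta=\mathbf e_j$. The next step moves the first nonzero coordinate towards zero. The root is reached from $(s_0,v)$ in $\|v\|$ steps.

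**Add a constant vector.** This has one state and one exit rule, with $J=\varnothing$.

**Transfer.** Fix a counter $x$, an integer $b\ge1$, and a vector $u$ with $u_x=0$. There is one state, with a loop rule that has $J=\varnothing$ and adds $u-b\mathbf e_x$. For each $0\le r<b$ there is an exit rule with $J=\{x\}$, $\xi=r\mathbf e_x$ and $\eta=0$.

The loop edges form lines, each with exactly one exit. The next step is towards that exit. If $x=bq+r$, the module sets $x$ to zero, adds $qu$, and branches on $r$. This takes $|q|+1$ steps. The case $b=1$, $u=0$ clears $x$.

**Sign.** This uses counters $x,y,k$ and two transfer states $s,s'$, with entry $s$. At $s$, transfer $x$ with $b=2$ and $u=\mathbf e_y$, and go to $s'$. At $s'$, transfer $y$ with $b=1$ and $u=\mathbf e_x$, and return to $s$ by a rule that also adds 1 to $k$. One cycle acts by
$$(x,y,k)\mapsto(y+\lfloor x/2\rfloor,\,0,\,k+1).$$

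Fix the other counters. Within $O(1+|x|+|y|)$ steps, every forward path joins one of two disjoint bi-infinite forward lines. One passes through all $(s;0,0,k)$, and the other through all $(s;-1,0,k)$.

Add exit rules at $(s;0,0,0)$ and $(s;-1,0,0)$, with $J=\{x,y,k\}$ and $\eta=0$. Redirect the next steps on each of the two lines towards and through its exit. The result is a module. From any configuration it exits in $O(1+|x|+|y|+|k|)$ steps. If it is entered with $y=0$, the exit taken records whether $x$ was nonnegative or negative.

### Instructions

Reserve a fixed number of counters as scratch space, and call the others *registers*. Let $\lambda(x)$ be the number of binary digits of $x$ if $x>0$, and $0$ otherwise. The basic modules implement these *instructions*:

- assign to a register a fixed integer affine function of the registers;
- divide a register by a constant, and branch on the remainder;
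- branch on an affine inequality;
- assign $\lambda(x)$ to a register.

For the first three, a value is read by transferring it to two scratch counters and transferring one copy back. Each of these instructions is then a finite composition of basic modules without cycles.

For the last, copy $x$ to scratch space and clear the target. While the copy is positive, halve it and add 1 to the target. That addition takes one step, and the other costs form a geometric series.

Every instruction begins and ends by clearing the scratch counters. Thus it has two properties.

- Started at its entry state, it acts correctly and leaves the scratch counters zero.
- Started at *any* of its configurations, it exits in $O(1+N)$ steps. Here $N$ is the total size of the scratch counters and of the registers named in the instruction. Other registers are unchanged, and the counters involved remain $O(1+N)$.

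The number of scratch counters is absolute. The implied constants may depend on the instruction. Absolute values and comparisons involving $\lambda$ need only boundedly many instructions and two auxiliary registers.

### Proof of Proposition 9

First let $f$ be admissible. Choose $\epsilon>0$ with $t(n)\ge cn^{1+\epsilon}$, and an integer $p>1/\epsilon$.

We may compute $\varphi$ on a one-tape Turing machine. Store the two halves of its tape in two registers, in a base determined by its alphabet. This gives a program $\Pi$ with an absolute number of registers $R_1,R_2,\dots$. Started with $R_1=k$ and its other registers zero, it halts with $R_1=\varphi(k)$. Its registers remain bounded by $2^{o(\varphi(k))}$. Since it never repeats a configuration, it executes at most $2^{o(\varphi(k))}$ instructions.

Take further registers $x,B,D,K$, and use the following program.

1. Set $K:=0$ and $R_1:=\lambda(x)$, and clear the other $R_j$.
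2. Run $\Pi$, inserting this *guard* before each of its instructions: set $K:=K+1$, and go to line 4 unless
$$K\ge0,\qquad p\lambda(K)\le\lambda(D),\qquad |R_j|\le D\ \text{ for all }j.$$
When $\Pi$ halts, go to line 3.
3. If $\lambda(B)\ge R_1$, go to Stop. Otherwise set $B:=2|B|+1$ and go to line 1.
4. Set $D:=2|D|+1$ and go to line 1.

*The initial partial round.* Start from any configuration of size at most $N$, where $N\ge1$. After boundedly many instructions, the first possibly partial, all guards are executed from their beginning. The counters are then still $O(N)$.

During line 2, $D$ is fixed and each guard increases $K$. A guard is passed only if $0\le K<2^{\lambda(D)/p}$ and all $|R_j|\le D$. So only $O(N^{1/p})$ guards are passed, and all counters remain $O(N)$. Within $O(N^{1+1/p})=O(t(N))$ steps, we reach Stop or the beginning of line 1, with size $O(N)$. In the first case we finish in $O(N)$ further steps.

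*The complete rounds.* From now on $x$ has a fixed value between instructions. Put $k=\lambda(x)$, and choose a constant $C$ with $2^k\le CN$. Set
$$H=2+t(CN),\qquad L=H^{1/(1+\epsilon)}.$$
Then $N=O(L)$ and $2^{\varphi(k)}=O(H)$.

Every run of $\Pi$ now has the correct input. All its guards are passed once $D$ exceeds a threshold of size $2^{o(\varphi(k))}=O(L)$. Hence $|D|=O(L)$ throughout, and line 4 is executed $O(\log H)$ times.

Line 3 always receives $R_1=\varphi(k)$. Hence $|B|=O(H)$ throughout, and line 3 is also executed $O(\log H)$ times.

Lines 1, 2 and 4 do not involve $B$. All counters they involve are $O(L)$, and each run of line 2 passes $O(L^{1/p})$ guards. Since $1/p<\epsilon$, their total cost is
$$O(L^{1+1/p}\log H)=O(H).$$
One execution of line 3 costs $O(|B|+L)$, and $|B|$ at least doubles between executions. So these executions cost $O(H)$ in total. Finally, Stop costs $O(H)$.

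Every configuration therefore reaches the root. We have a tree machine with $\tau(N)=O(t(CN))$.

*The peak size.* Start at line 1 with $x=n$ and all other counters zero. The program enters Stop only when $\lambda(B)\ge\varphi(\lambda(n))$. At that point $B\ge2^{\varphi(\lambda(n))-1}\ge t(n)/C$. So $P(n)\ge t(n)/C$.

*The logarithmic case.* For $t(n)=n(\log_22n)^{\beta/2}$, use this program instead.

1. Set $R:=\lambda(x)+\lfloor\beta\lambda(\lambda(x))/2\rfloor$.
2. If $\lambda(B)\ge R$, go to Stop. Otherwise set $B:=2|B|+|x|+1$ and go to line 1.

Each round consists of boundedly many instructions. For $x\ge1$, the value $2^R$ is within a constant factor of $t(x)$; for $x\le0$ it is $1$.

From a configuration of size at most $N$, the partial round and the first complete round cost $O(N)$. In later rounds $B>|x|$, each round costs $O(B)$, and $B$ at least doubles between rounds. Also $B=O(t(CN))$ throughout. Hence $\tau(N)=O(t(CN))$. Starting at line 1 with $x=n$ gives $P(n)\ge t(n)/C$, as before.

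Both programs use an absolute number of counters. Adding unused counters, which Stop clears, gives a common value of $d$. ∎

## 7. Proof of Theorem 1

Take $d$ from Proposition 9, and put $\mathbf A=\mathbf A_d$. Given $f$, take the corresponding function $t$ and tree machine, so that $t^2\simeq f$. Since $t(n)/n$ is nondecreasing, $\kappa(n)=O(t(Cn)/n)$. Theorem 2 gives a subgroup $G\le\mathbf A$ of type F with
$$t^2\preceq P^2\preceq\delta_G\preceq t^2.$$
This proves (a).

For (b), let $S_m$ be the kernel of the map $\mathbb F^{m+1}\to\mathbb Z$ sending every standard generator to 1. By Stallings [S] and Bieri [Bi], $S_m$ is of type $F_m$ but not $F_{m+1}$. Its Dehn function is quadratic, by [DERY] for $m=2$ and by [CF] for all $m\ge2$.

The group $G\times S_m\le\mathbf A\times\mathbb F^{m+1}$ is of type $F_m$. It is not of type $F_{m+1}$, because that property passes to retracts. It retracts onto $G$, and sorting a word of length $n$ into its two factors takes at most $n^2$ commutations. Therefore
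$$f\simeq\delta_G\preceq\delta_{G\times S_m}\preceq\delta_G+\delta_{S_m}+n^2\simeq f.\qquad∎$$
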